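# Quadratic collisions of invariant curves and the generic density of Type I energies for quasi-periodic Schrödinger cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Schrödinger cocycle with an analytic potential over an irrational rotation of the circle. At an edge of a spectral gap with positive Lyapunov exponent, its two invariant curves collide.

We show that, for every irrational frequency and a typical potential, Avila's acceleration equals one at every such edge, because the collision is a single quadratic tangency. It follows that Type I energies are open and dense in the supercritical spectrum. This proves the supercritical case of a conjecture of Ge and Jitomirskaya, with genericity understood in the sense of either Baire category or prevalence.

For Diophantine frequencies and prevalent potentials, we also prove the Haro–de la Llave power laws at every such edge. The angle between the curves closes linearly, and the Lyapunov exponent has a square root singularity.

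## 1. Introduction

A quasi-periodic Schrödinger cocycle acts on the projective line as a quasi-periodically forced map. For energies in a spectral gap, this map has an attracting and a repelling invariant curve. If the Lyapunov exponent is still positive at the edge of the gap, the curves collide there without coinciding. Some of the first strange non-chaotic attractors were found in this way [Her83].

For analytic potentials, Avila's global theory [Avi15] attaches an integer to each energy, called the *acceleration*. It is at least one on the *supercritical* spectrum, the part where the Lyapunov exponent is positive. The supercritical energies where it equals one are said to be of *Type I* [GJY26a]. Much of the theory of the almost Mathieu operator has been extended to these energies. This includes the sharp arithmetic transition, the ½-Hölder continuity of the integrated density of states at Diophantine frequencies [GJ24], and the opening of all gaps [LXZ26].

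How common are such energies? Ge and Jitomirskaya [GJ24, Section 1.1] conjecture that, for a generic analytic potential, they are open and dense in the spectrum. Higher acceleration cannot simply be perturbed away. For Diophantine frequencies, Liang, Wang and Xu [LWX26] showed that typical small perturbations of $2\lambda\cos 2\pi k\theta$, $\lambda>1$, have each of the accelerations $1,\dots,k$ on a set of positive measure. The different question of how often the *whole* spectrum is of Type I is taken up in [LWWZ26].

We prove the conjectured density in the supercritical spectrum, for a residual and prevalent set of potentials. The frequency is any irrational number, and the potential need not be large or close to a particular model. As far as we know, this is new even for Diophantine frequencies and large coupling.

The guiding idea comes from Ohlson Timoudas' study of a torus collision in the forced quadratic family [Ohl15]. At a given distance from the collision, one works at a single scale adapted to that distance. At this scale the separation of the curves looks like $\varepsilon+(\theta-\theta_c)^2$, and all asymptotics can be read off from that profile. We let the distance from the collision be an *imaginary* shift of the phase. The double zero of the profile then gives acceleration one.

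The same profile answers a second question. Haro and de la Llave [HL06] observed numerically that, when hyperbolicity breaks down, the minimal angle between the invariant directions vanishes linearly and the Lyapunov exponent follows a power law. The linear law was proved for a class of examples in [BS08]. Both laws were proved at the bottom of the spectrum for large potentials with a unique non-degenerate minimum [Ohl18, FO18]. Other edges have been treated for special potentials: see [Pui06] for the approach through reducibility, and [XGW20] for exact ½-Hölder continuity with large potentials of cosine type. We obtain both laws at all supercritical edges of almost every analytic potential.

In [Ohl15], the quadratic profile is built into the model and carried through an induction. We have no initial scale at which it is known. Instead we deduce it from the fact that an edge is a semiconcave function of the potential, and so has controlled second differences almost everywhere. Arguments of this kind give generic uniqueness and non-degeneracy of minimizers in Lagrangian dynamics [Mañ96, KZ17]. The generic simplicity of edges for periodic operators is proved in [KR00]. We also use the interpolation idea of [Jit99] and a Green's function estimate from [BG00]. Descriptions of the acceleration as half a number of zeros appear, in other forms, in [HS22, LWX26].

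Two parts of the conjecture are not settled here. In [GJ24] the word "generic" is glossed as "open and dense", and we do not show that our set of potentials contains an open dense set. Nor do we treat subcritical energies, where Type I is defined differently.

## 2. Model and results

Let $\mathbb T=\mathbb R/\mathbb Z$, and for $x\in\mathbb T$ let $|x|$ be its distance to $0$. Fix an irrational $\omega$ and $h>0$. We call $\omega$ *Diophantine* if $\operatorname{dist}(k\omega,\mathbb Z)\ge c|k|^{-\tau}$ for some $c>0$, $\tau\ge1$ and all $k\neq0$.

Let $X_h$ be the real Banach space of continuous 1-periodic functions on $|\operatorname{Im}z|\le h$ which are holomorphic in the interior and real on $\mathbb R$. For $v\in X_h$, set
$$(H_\theta\psi)(n)=\psi(n+1)+\psi(n-1)+v(\theta+n\omega)\psi(n).$$
For real $\theta$, the spectrum $\Sigma=\Sigma(v)$ on $\ell^2(\mathbb Z)$ does not depend on $\theta$. A *gap* is a component of $\mathbb R\setminus\Sigma$, and an *edge* is a finite endpoint of a gap.

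The cocycle and its iterates are
$$A(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad M_m(\theta)=A(\theta+(m-1)\omega)\cdots A(\theta).$$
The Lyapunov exponent and the acceleration are
$$L(E,y)=\lim_{m\to\infty}\frac1m\int_{\mathbb T}\log\|M_m(\theta+iy)\|\,d\theta,\qquad \kappa(E)=\frac1{2\pi}\partial_y^+L(E,0).$$
We write $L(E)=L(E,0)$ and $\Sigma^+=\{E\in\Sigma:L(E)>0\}$.

We will use the following known results.

**Proposition 2.1.**

a) [BJ02, Avi15] *The exponent $L(E)$ is continuous in $(v,E)$, and $L(E,y)$ is even and convex in $y$. The acceleration is an integer, is upper semicontinuous in $(v,E)$, and is at least $1$ on $\Sigma^+$.*

b) [Fur97] *For every $\eta>0$, $\sup_{\theta\in\mathbb T}\|M_m(\theta)\|\le C_\eta e^{(L(E)+\eta)m}$.*

c) [Joh86, DFLY16] *The cocycle $A(\cdot+iy)$ is uniformly hyperbolic if and only if there is no $\theta\in\mathbb T$ for which $H_{\theta+iy}u=Eu$ has a non-zero bounded solution. For $y=0$, this holds if and only if $E\notin\Sigma$.*

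d) [GJY26b, Theorem 1.1] *For every analytic $v$ and every irrational $\omega$, the set $\Sigma^+$ contains no interval.*

For $E$ in a gap, let $u_\pm$ be the solutions of $H_\theta u=Eu$ which decay at $\pm\infty$. The lines spanned by $(u_\pm(0),u_\pm(-1))$ form the two invariant curves. Let $\alpha(E)$ be the minimum over $\theta$ of the angle between these lines.

Finally, put $w_{2k-1}(\theta)=\cos2\pi k\theta$ and $w_{2k}(\theta)=\sin2\pi k\theta$, and fix $\Gamma>2\pi h$. Let $t_1,t_2,\dots$ be independent, with $t_j$ uniform on $[-e^{-\Gamma j},e^{-\Gamma j}]$. We say that a property holds for *almost every* $v$ if, for every $v_0\in X_h$, it holds almost surely for
$$v_t=v_0+\sum_{j\ge1}t_jw_j .$$
This is prevalence with an explicit transverse measure. Such a property holds on a dense subset of $X_h$.

**Main Theorem.** *Let $\omega$ be irrational. The following hold for almost every $v$, and also for every $v$ in a residual subset of $X_h$.*

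i) *Every edge $E_0$ with $L(E_0)>0$ has $\kappa(E_0)=1$.*

ii) *The set $\{E\in\Sigma^+:\kappa(E)=1\}$ is relatively open and dense in $\Sigma^+$.*

*If $\omega$ is Diophantine, then the following also hold for almost every $v$, at every edge $E_0$ with $L(E_0)>0$, as $E\to E_0$ from within the gap.*

iii) *There is a constant $C_1>0$ such that*
$$\alpha(E)=C_1|E-E_0|+o(|E-E_0|).$$
*Moreover, $E_0$ is an eigenvalue of some $H_\theta$, with an exponentially decaying eigenfunction.*

iv) *There is a constant $C_2>0$ such that*
$$L(E)=L(E_0)+C_2|E-E_0|^{1/2}+o(|E-E_0|^{1/2}).$$

Statements i) and ii) are Corollary 5.2. Statements iii) and iv) follow from Propositions 3.6, 5.3 and 5.4.

*Remark.* Some potentials must be excluded, since $2\lambda\cos2\pi k\theta$ with $\lambda>1$ has acceleration $k$ on its whole spectrum.

*Remark.* Proposition 2.1 d) is used only to deduce ii) from i). For Diophantine frequencies, see also [HSY26].

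The mechanism is as follows. An approximate eigenfunction at an edge defines a probability measure on $\mathbb T$, which is an approximate derivative of the edge with respect to $v$. For typical $v$, all these measures must be very close to one another. Two collision points would give two different measures. A collision flatter than quadratic would let the measure slide along the circle at too small a cost in energy.

Section 3 collects the preparatory lemmas and proves that the measures are close. Section 4 derives the quadratic profile. Section 5 reads off the acceleration, the angle and the Lyapunov exponent, in that order. Two technical lemmas are placed in the appendix.

## 3. Some preparations

We first choose the scales at which we will work. Let $\mathcal N$ be the set of all positive integers if $\omega$ is Diophantine, and the set of continued fraction denominators of $\omega$ otherwise.

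**Lemma 3.1.** *There are $C_0\ge1$ and $0<\sigma\le1$ such that, for $N\in\mathcal N$, a closed arc of length $s$ contains at most $1+C_0Ns^\sigma$ of any $N$ consecutive points $\theta+n\omega$.*

*Proof.* If $N$ is a denominator, the points are $1/(2N)$-separated. If $\omega$ is Diophantine, successive visits to the arc are at least $(c/s)^{1/\tau}$ steps apart. ∎

All asymptotics refer to $N\to\infty$ in $\mathcal N$, and are uniform in phases, sites and sequences. Two symbols may change their value from one occurrence to the next:

- $T\ge1$ denotes a quantity with $\log T=o(N)$.
- $\nu$ denotes a bound $e^{-cN}$. Here $c>0$ depends only on $v$, $\omega$ and the edge considered, and not on the auxiliary parameters $\beta,\eta$ below.

The next lemma says that solutions are exponentially small compared with their surroundings, except on a bounded number of blocks.

**Lemma 3.2.** *Let $E=0$, and suppose that $L=L(0)>0$. There is an integer $D$ such that the following holds for every $0<\beta<1$ and all large $N$, with $m=\lfloor\beta N\rfloor$.*

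*Let $\theta\in\mathbb T$, and let $I$ be an interval of at most $N$ integers. Then there is a set $S\subset I$, made of at most $D$ intervals and with $\#S\le Dm$, such that*
$$|\psi(n)|\le e^{-Lm/4}\max_{|k-n|\le m}|\psi(k)|+e^{Lm/4}\max_{|k-n|\le m}|(H_\theta\psi)(k)|\tag{3.1}$$
*for every $n\in I\setminus S$ and every sequence $\psi$.*

*Proof.* Let $Q$ be the sum of the squares of the entries of $M_m$. It is holomorphic and bounded by $e^{Cm}$ on the strip. Hence its Fourier truncation $Q_0$ of degree $d=D_0m$ satisfies $|Q-Q_0|\le1$ on $\mathbb T$, for an integer $D_0$ independent of $\beta$.

Call $j\in\mathbb Z$ *bad* if $\|M_m(\theta+j\omega)\|\le e^{0.9Lm}$. Since $\|M_m(x+\omega)\|\le C\|M_m(x)\|$, there is a constant $0<c<1$ such that, when $j$ is bad,
$$\|M_m(\theta+j'\omega)\|\le e^{0.95Lm}\qquad\text{for } j\le j'\le j+cm.$$

Set $D=\lceil3D_0/c\rceil+1$. Suppose that an interval of $N$ integers contains $D$ bad points at mutual distances at least $m$. The first $D-1$ of them provide $2d+1$ orbit points $x_j$ with $|Q_0(x_j)|\le3e^{1.9Lm}$, whose indices form at most $D$ subintervals. Lagrange's formula
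$$Q_0(x)=\sum_jQ_0(x_j)\prod_{k\ne j}\frac{\sin\pi(x-x_k)}{\sin\pi(x_j-x_k)}$$
and Lemma A.1 give $\max_{\mathbb T}Q\le Te^{1.9Lm}$. This is impossible for large $N$, because subadditivity gives $\max_{\mathbb T}\|M_m\|\ge e^{Lm}$.

The $n\in I$ for which $j=n-\lfloor m/2\rfloor$ is bad can therefore be covered by at most $D$ subintervals of $I$, each with at most $m$ integers. Let $S$ be their union.

Now take $n\in I\setminus S$. Up to sign, the entries of $M_m(\theta+j\omega)$ are the determinants of the restrictions $H_\Lambda$ of $H_\theta$ to the four intervals $\Lambda=[j_1,j_2]$ with $j_1\in\{j,j+1\}$ and $j_2\in\{j+m-2,j+m-1\}$. One of them has $|\det H_\Lambda|\ge\frac12e^{0.9Lm}$. Cramer's rule and Proposition 2.1 b) give
$$|H_\Lambda^{-1}(n,k)|\le Te^{0.1Lm-L|n-k|}.$$
Since $n$ is at distance at least $m/2-2$ from $j_1$ and $j_2$, (3.1) follows from
$$\psi(n)=\sum_{k\in\Lambda}H_\Lambda^{-1}(n,k)(H_\theta\psi)(k)-H_\Lambda^{-1}(n,j_1)\psi(j_1-1)-H_\Lambda^{-1}(n,j_2)\psi(j_2+1).\qquad∎$$

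We turn to the dependence of an edge $E_0$ on the potential. To a pair $(\theta,\psi)$, where $\theta\in\mathbb T$ and $0\ne\psi\in\ell^2(\mathbb Z)$, we associate its *defect* and its *measure*
$$\frac{\|(H_\theta-E_0)\psi\|}{\|\psi\|},\qquad \mu_{\theta,\psi}=\frac1{\|\psi\|^2}\sum_n|\psi(n)|^2\delta_{\theta+n\omega}.$$
We write $\mu(p)=\int p\,d\mu$, and $\|p\|_\infty$ for the supremum norm on $\mathbb T$.

**Definition 3.3.** The edge $E_0$ is *rigid* if there is a $B>0$ such that
$$|\mu(p)-\mu'(p)|\le e^{Bd}\|p\|_\infty\sqrt\Delta\tag{3.2}$$
whenever $p$ is a real trigonometric polynomial of degree at most $d$, with $d\ge1$, and $\mu,\mu'$ are the measures of two pairs with defect at most $\Delta$.

Conjugation by $(-1)^n$ replaces $(v,E)$ by $(-v,-E)$, and preserves defects, measures, angles, $L$ and $\kappa$. It is therefore enough to treat right endpoints of gaps.

Fix $E_1\in\mathbb R$ and $0<g<1$. Suppose that $\operatorname{dist}(E_1,\Sigma(v))\ge g$, and that there is spectrum to the right of $E_1$. Put
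$$E_*(v)=\min\big(\Sigma(v)\cap(E_1,\infty)\big).$$
For real $w$ with $\|w\|_\infty<g$, we have $|E_*(v+w)-E_*(v)|\le\|w\|_\infty$. The following is a form of Temple's inequality.

**Lemma 3.4.** *Let $\mu$ be the measure of a pair with defect at most $\Delta\le g/4$ at $E_0=E_*(v)$. If $\|w\|_\infty\le g/4$, then*
$$E_*(v+w)\le E_*(v)+\mu(w)+\Delta+\frac2g(\Delta+\|w\|_\infty)^2 .$$

*Proof.* Normalize $\psi$, let $H'$ be the operator with potential $v+w$, and put $\bar E=\langle\psi,H'\psi\rangle$. Since $H'$ has no spectrum between $E_1$ and $E'=E_*(v+w)$,
$$0\le\langle\psi,(H'-E_1)(H'-E')\psi\rangle=\|(H'-\bar E)\psi\|^2+(\bar E-E_1)(\bar E-E').$$
Here $\|(H'-\bar E)\psi\|\le\|(H'-E_0)\psi\|\le\Delta+\|w\|_\infty$. Also $|\bar E-E_0-\mu(w)|\le\Delta$, so $\bar E-E_1\ge g/2$. Solving for $E'$ gives the claim. ∎

**Lemma 3.5.** *The measure of a pair with defect at most $\Delta$ satisfies $|\mu(v')|\le C\sqrt\Delta$.*

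*Proof.* We may assume that $\Delta>0$ is small. Translating $v$ does not change the spectrum. Lemma 3.4 with $w=v(\cdot+s)-v$ therefore gives $0\le s\mu(v')+C(\Delta+s^2)$. Take $s=\pm\sqrt\Delta$. ∎

**Proposition 3.6.** *For almost every $v$, all edges are rigid.*

*Proof.* Fix $v_0$ and rational $E_1,g$. Let $\Omega$ be the set of $t$ for which $\operatorname{dist}(E_1,\Sigma(v_t))\ge2g$ and $E_*(v_t)$ is defined. By countability, it suffices to prove that $E_*(v_t)$ is rigid for almost every $t\in\Omega$. On $\Omega$, define the measurable functions
$$\Lambda_j(t)=\sup_{0<x\le g/4}\frac{2E_*(v_t)-E_*(v_t+xw_j)-E_*(v_t-xw_j)}{x^2}.$$

Freeze all coordinates except $s=t_j$, and write $f(s)=E_*(v_t)$. If $s_0$ corresponds to a point of $\Omega$, then $f$ is defined and 1-Lipschitz on $|s-s_0|\le g$. There are pairs with arbitrarily small defect, so Lemma 3.4 gives
$$f(s+x)+f(s-x)-2f(s)\le4x^2/g\qquad\text{for small }x.$$
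Hence $F(s)=f(s)-2(s-s_0)^2/g$ is concave and 5-Lipschitz on this interval, and $-F''$ is a positive measure of mass at most $10$.

For $|s-s_0|\le g/2$, the quantity $\Lambda_j$ is at most twice the Hardy–Littlewood maximal function of this measure at $s$. At most $C/g$ such intervals cover the section of $\Omega$. The weak type inequality and Fubini's theorem give
$$\mathbb P\{t\in\Omega:\Lambda_j(t)>\lambda\}\le C_g\,e^{\Gamma j}/\lambda .$$
By the Borel–Cantelli lemma, almost every $t\in\Omega$ satisfies $\Lambda_j(t)\le C(t)j^2e^{\Gamma j}$ for all $j$.

Fix such a $t$, and two pairs with defect at most $\Delta$, where $0<\Delta\le g^2/16$. Put $x=\sqrt\Delta$. Apply Lemma 3.4 to the first pair with $w=xw_j$, and to the second with $w=-xw_j$. Adding the two inequalities gives
$$\mu'(w_j)-\mu(w_j)\le(\Lambda_j(t)+2+16/g)\sqrt\Delta .$$
The pairs may be exchanged. Now expand $p$ in $1,w_1,\dots,w_{2d}$, with coefficients bounded by $2\|p\|_\infty$, to obtain (3.2). The case $\Delta=0$ follows by taking a limit, and for $\Delta>g^2/16$ the inequality is trivial once $B$ is large. ∎

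## 4. The collision at a fixed scale

In this section, $E_0$ is a rigid edge with positive Lyapunov exponent. We show first that there is only one collision point. We then damp the operator at the visits to a small arc around that point, which makes it invertible. Finally, we remove the damping and find that its effect is described by one scalar function with a quadratic zero.

We normalize so that $E_0=0$, with the gap on the left, and write $L=L(0)$. Proposition 2.1 c) gives a bounded real solution at some phase. Shift it to sites where its modulus is nearly maximal, pass to a limit, and translate $v$. We may then assume that
$$H_0u=0,\qquad |u(n)|\le u(0)=1\quad\text{for all }n,\tag{4.1}$$
with $u$ real. These normalizations preserve rigidity.

### 4.1. A single collision point

We test (3.2) with a polynomial which vanishes wherever a given approximate eigenfunction can be large.

**Lemma 4.1.** *For every $\eta>0$ there is a $c>0$ such that the following holds for large $N$. Suppose that $\psi\ne0$ is supported in an interval $I$ of at most $N$ integers, and that $\|H_\theta\psi\|\le e^{-\eta N}\|\psi\|$. Then there is an $n$ with $\psi(n)\ne0$ and $|\theta+n\omega|\le e^{-cN}$.*

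*Proof.* We begin by constructing a reference pair. Apply Lemma 3.2 at phase $0$ to $[-N/4,N/4]$, with $\beta=1/(10D)$. At most $N/10$ sites are excluded, so there are $n_-<0<n_+$ such that (3.1) holds at $n_--1,n_-,n_+,n_++1$. The restriction of $u$ to $[n_-,n_+]$ then has defect at most $\nu$, and its measure $\mu_*$ gives mass at least $1/N$ to the point $0$. By decreasing $\eta$, we may assume that this defect is at most $e^{-\eta N}$.

Now let $\|\psi\|=1$. Apply Lemma 3.2 to $\theta$ and $I$, with
$$\beta=\min\{1/2,\ \eta/L,\ \eta/(4BD)\}.$$
It gives $|\psi(n)|\le2e^{-Lm/4}$ for $n\notin S$.

Choose $n_0\in I$ minimizing $|\theta+n_0\omega|$. Let $S'=S\cup\{n_0\}$ if $\psi(n_0)\ne0$, and $S'=S\setminus\{n_0\}$ otherwise. The polynomial
$$p(x)=\prod_{n\in S'}\big(2\sin\pi(x-\theta-n\omega)\big)^2$$
is non-negative and has degree at most $Dm+1$. By Lemma A.1, $\|p\|_\infty\le T$. It vanishes at $\theta+n\omega$ whenever $n\in S$ and $\psi(n)\neq0$, so $\mu_{\theta,\psi}(p)\le Te^{-Lm/2}$. Rigidity yields
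$$\frac{p(0)}N\le\mu_*(p)\le Te^{-Lm/2}+Te^{BDm-\eta N/2}\le e^{-3cN}$$
for some $c=c(\eta)>0$.

If $\psi(n_0)=0$, Lemma A.1 gives $p(0)\ge1/T$, a contradiction. Hence $\psi(n_0)\ne0$, and the same lemma gives $p(0)\ge|\theta+n_0\omega|^2/T$. ∎

### 4.2. The damped operator

By Lemma 4.1, every good approximate eigenfunction passes through a small arc around $0$. Absorbing it there should make the operator invertible.

Let $J$ be the closed arc centred at $0$ of length $(2C_0N)^{-1/\sigma}$, and put $Z_\theta=\{n:\theta+n\omega\in J\}$. By Lemma 3.1, distinct points of $Z_\theta$ are at least $N$ apart. Let $P_\theta$ be multiplication by the indicator function of $Z_\theta$, and set
$$K_\theta=H_\theta+iP_\theta .$$

**Proposition 4.2.** *There is a $\gamma>0$ such that, for large $N$, every $K_\theta$ is invertible on $\ell^2(\mathbb Z)$ and*
$$|K_\theta^{-1}(n,k)|\le Te^{-2\gamma|n-k|}.$$

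*Proof.* We first claim that
$$\|\psi\|\le T\|K_\theta\psi\|\tag{4.2}$$
whenever $\psi$ is supported in an interval of at most $N$ integers. Fix $\eta>0$, and suppose that $\|\psi\|=1$ and $\|K_\theta\psi\|\le e^{-3\eta N}$. Then
$$\|P_\theta\psi\|^2=|\operatorname{Im}\langle\psi,K_\theta\psi\rangle|\le e^{-3\eta N}.$$
So $\psi-P_\theta\psi$ has defect at most $e^{-\eta N}$ and vanishes on $Z_\theta$. For large $N$ this contradicts Lemma 4.1. Since $\eta$ was arbitrary, (4.2) follows.

Next fix a small $\beta$, and put $m=\lfloor\beta N\rfloor$ and $\ell=(2D+9)m$, so that $2\ell+1\le N$. Given $n$, apply Lemma 3.2 to $[n-\ell+m,n+\ell-m]$. Remove from this interval the set $S$ and all sites within distance $m$ of $Z_\theta$. At most $(D+3)m$ sites are removed, so two adjacent sites remain on each side of $n$. Call them $n_--1,n_-$ and $n_+,n_++1$. At these four sites, (3.1) holds with $K_\theta$ in place of $H_\theta$.

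Let $\psi$ be any sequence. The vectors $K_\theta(1_{[n_-,n_+]}\psi)$ and $1_{[n_-,n_+]}K_\theta\psi$ differ by four terms, whose moduli are the values of $|\psi|$ at those sites. Applying (4.2) to $1_{[n_-,n_+]}\psi$, we get for large $N$
$$|\psi(n)|\le e^{-Lm/5}\max_{|k-n|\le\ell}|\psi(k)|+e^{Lm/3}\max_{|k-n|\le\ell}|(K_\theta\psi)(k)|.\tag{4.3}$$

Taking $\ell^2$-norms in $n$ costs a factor of at most $\sqrt N$, and shows that $K_\theta$ is bounded below. Its adjoint is its complex conjugate, so $K_\theta$ is invertible.

For $\psi=K_\theta^{-1}\delta_k$, (4.3) gives $\sup|\psi|\le2e^{Lm/3}$. The last term in (4.3) vanishes when $|n-k|>\ell$, so iteration gives
$$|\psi(n)|\le2e^{Lm/3}e^{-\frac{Lm}5(|n-k|/\ell-1)}\le e^{L\beta N}e^{-2\gamma|n-k|},\qquad 2\gamma=\frac L{5(2D+9)}.$$
Since $\gamma$ does not depend on $\beta$, and $\beta$ is arbitrarily small, we are done. ∎

For $s\ge0$, consider the matrices $Y$ on $\mathbb Z$ with
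$$\|Y\|_s=\sum_de^{s|d|}\sup_n|Y(n,n+d)|<\infty.$$
They form a Banach algebra, which acts boundedly on both $\ell^2$ and $\ell^\infty$. We have just shown that $\|K_\theta^{-1}\|_\gamma\le T$.

By a Neumann series, there is a radius $r$, with $1/T\le r\le|J|/2$, such that
$$R_\theta(z,\varepsilon)=(H_z+\varepsilon+iP_\theta)^{-1}$$
is holomorphic for $|z-\theta|,|\varepsilon|\le4r$ and satisfies $\|R_\theta\|_\gamma\le T$. Here the damped sites are held fixed while $z$ varies. By Cauchy's estimates, the derivatives of order at most three are also bounded by $T$ when $|z-\theta|,|\varepsilon|\le2r$. The matrix $R_\theta$ is symmetric, and
$$R_{\theta+\omega}(z+\omega,\varepsilon)(n,k)=R_\theta(z,\varepsilon)(n+1,k+1).\tag{4.4}$$

### 4.3. The quadratic profile

For $\theta\in J$, define
$$\chi=R_\theta(z,\varepsilon)\delta_0,\qquad\varphi_\theta(z,\varepsilon)=1-i\chi(0).$$
To see what $\varphi_\theta$ measures, suppose that only the site $0$ were damped. Then it would equal $d/(d+i)$, where $d=u_+(1)/u_+(0)-u_-(1)/u_-(0)$ is the separation of the two invariant curves.

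We have $c\le\|\chi\|\le T$ and $|\chi(n)|\le Te^{-\gamma|n|}$. All other damped sites satisfy $|n|\ge N$, so
$$(H_z+\varepsilon)\chi=\varphi_\theta\,\delta_0+O(\nu)\quad\text{in }\ell^2.\tag{4.5}$$
Differentiating the inverse gives
$$\partial_z\varphi_\theta=i\sum_nv'(z+n\omega)\chi(n)^2,\qquad\partial_\varepsilon\varphi_\theta=i\sum_n\chi(n)^2.\tag{4.6}$$

**Proposition 4.3.** *There are complex numbers $a=a_N$ and $b=b_N$, with $1/T\le|a|,|b|\le T$, such that for $|\theta|,|z|,|\varepsilon|\le r$,*
$$\begin{aligned}
\varphi_\theta(z,\varepsilon)&=az^2+b\varepsilon+O\big(T(|z|^3+|z\varepsilon|+|\varepsilon|^2)+\nu\big),\\
\partial_z\varphi_\theta(z,\varepsilon)&=2az+O\big(T(|z|^2+|\varepsilon|)+\nu\big),\\
\partial_\varepsilon\varphi_\theta(z,\varepsilon)&=b+O\big(T(|z|+|\varepsilon|)+\nu\big).
\end{aligned}\tag{4.7}$$
*Moreover, for any choice of radii $0<r'\le r$ with $\log(1/r')=o(N)$,*
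$$|\varphi_\theta(\theta,0)|\ge1/T\qquad\text{for }\theta\in J,\ |\theta|\ge r'.\tag{4.8}$$

*Proof. The expansion.* We have $R_\theta-R_0=iR_\theta(P_0-P_\theta)R_0$, and $P_0-P_\theta$ is supported in $|n|\ge N$. So $\varphi_\theta-\varphi_0$ and its first derivatives are $O(\nu)$, and it suffices to expand $\varphi_0$.

For real $x$, write $\chi_x=R_0(x,0)\delta_0$. The bounded solution (4.1) satisfies $K_0u=iP_0u$, and hence
$$u=iR_0(0,0)P_0u.\tag{4.9}$$
It follows that $\chi_0(n)=-iu(n)+O(\nu)$ for $|n|\le N/2$. In particular, $\varphi_0(0,0)=O(\nu)$. By (4.5), the pair $(0,\chi_0)$ has defect $O(\nu)$.

Since $u$ is real, we also have $\sum_n\big|\chi_0(n)^2+|\chi_0(n)|^2\big|=O(\nu)$. Now (4.6) and Lemma 3.5 give
$$\partial_z\varphi_0(0,0)=-i\|\chi_0\|^2\mu_{0,\chi_0}(v')+O(\nu)=O(\nu),$$
$$b:=\partial_\varepsilon\varphi_0(0,0)=-i\|\chi_0\|^2+O(\nu).$$
Taylor's formula proves (4.7) with $a=\frac12\partial_z^2\varphi_0(0,0)$. All the bounds on $a$ and $b$ are now clear, except the lower bound on $|a|$.

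*The lower bound on $|a|$.* Fix a small $\beta$, and put $m=\lfloor\beta N\rfloor$. The polynomial
$$p(x)=\sin(2\pi x)\prod_{0<|n|\le m}\big(2\sin\pi(x-n\omega)\big)^2$$
has degree $2m+1$. By Lemma A.1 and Bernstein's inequality, its $C^2$-norm is at most $T$, and $p'(0)\ge1/T$. Consider
$$\Phi(x)=\mu_{x,\chi_x}(p)=\sum_np(x+n\omega)W_n(x),\qquad W_n(x)=\frac{|\chi_x(n)|^2}{\|\chi_x\|^2}.$$
For $|x|\le r$, the weight $W_n$ and its first two derivatives are bounded by $Te^{-\gamma|n|}$. Thus $|\Phi''|\le T$.

We have $p(n\omega)=0$ for $|n|\le m$, and $p'(n\omega)=0$ for $0<|n|\le m$. Also $W_0(0)\ge1/T$, since $|\chi_0(0)|=1+O(\nu)$. Therefore
$$\Phi'(0)=p'(0)W_0(0)+O(Te^{-\gamma m})\ge1/T.$$

Take $x=e^{-\eta N}$. Here $\eta>0$ is independent of $\beta$, and so small that the errors $\nu$ above are at most $x^3$. Then $\Phi(x)-\Phi(0)\ge x/T$. By (4.5) and (4.7), the pairs $(0,\chi_0)$ and $(x,\chi_x)$ both have defect at most $T(|a|x^2+x^3)$. Squaring (3.2) gives
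$$x^2\le Te^{4Bm}(|a|x^2+x^3).$$
If $4B\beta<\eta$, it follows that $|a|\ge e^{-5B\beta N}$ for large $N$. Since $\beta$ is arbitrarily small, $|a|\ge1/T$.

*Proof of (4.8).* Suppose that, for some $\eta>0$ and infinitely many $N$, there is a $\theta\in J$ with $|\theta|\ge r'$ and $|\varphi_\theta(\theta,0)|\le e^{-\eta N}$. By (4.5), the restriction of $R_\theta(\theta,0)\delta_0$ to $|n|<N/2$ has exponentially small defect. Lemma 4.1 gives an $n$ with $|n|<N/2$ and $|\theta+n\omega|\le e^{-cN}$. This $n$ belongs to $Z_\theta$, so $n=0$. That contradicts $|\theta|\ge r'$. ∎

We can now remove the damping. Write $G(z,\varepsilon)=(H_z+\varepsilon)^{-1}(0,0)$.

**Proposition 4.4.** *Let $y,\varepsilon\in[-r,r]$, and write $z=\theta+iy$. Suppose that $|\varphi_\theta(z,\varepsilon)|\ge e^{-\gamma N/4}$ for all $\theta\in J$. Then, for large $N$, the operator $H_z+\varepsilon$ is invertible on $\ell^2$ and on $\ell^\infty$ for all $\theta\in\mathbb T$. Moreover,*
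$$\int_{\mathbb T}w(z)G(z,\varepsilon)\,d\theta=\int_{\mathbb T}w(z)R_\theta(z,\varepsilon)(0,0)\,d\theta+\int_J\frac{\partial\varphi_\theta}{\varphi_\theta}(z,\varepsilon)\,d\theta+O(\nu),\tag{4.10}$$
*where $(w,\partial)$ is either $(v',\partial_z)$ or $(1,\partial_\varepsilon)$.*

*Proof.* Write $R=R_\theta(z,\varepsilon)$ and $P=P_\theta$. By (4.4), the diagonal of $1-iPRP$ equals $\varphi_{\theta+n\omega}(z+n\omega,\varepsilon)$ at $n\in Z_\theta$, and $1$ elsewhere. The off-diagonal part has $\|\cdot\|_0$-norm at most $Te^{-\gamma N}$. So this matrix is invertible in the algebra with $s=0$, and its inverse differs from the inverse of its diagonal by $O(Te^{-\gamma N/2})$.

The identity
$$(H_z+\varepsilon)^{-1}=R+iRP(1-iPRP)^{-1}PR$$
proves the invertibility, and gives
$$G(z,\varepsilon)=R(0,0)+i\sum_{n\in Z_\theta}\frac{R(0,n)^2}{\varphi_{\theta+n\omega}(z+n\omega,\varepsilon)}+O(\nu).$$
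Multiply by $w(z)$ and integrate. In the $n$-th term, take $\theta+n\omega\in J$ as the new variable. By (4.4), the sum becomes
$$\int_J\frac{i\sum_nw(z-n\omega)\chi(-n)^2}{\varphi_\theta(z,\varepsilon)}\,d\theta.$$
By (4.6), the numerator is $\partial\varphi_\theta$. ∎

## 5. Proof of the main theorem

The three parts of this section deal with the acceleration, the angle and the Lyapunov exponent. Whenever a rigid edge is considered, we keep the normalizations of Section 4.

### 5.1. The acceleration at the edges

We compare (4.10) at the heights $y$ and $-y$, for an exponentially small $y$. Everything cancels except the contribution from the double zero of the profile.

**Proposition 5.1.** *For every irrational $\omega$, a rigid edge with positive Lyapunov exponent has acceleration one.*

*Proof.* Let $\varepsilon=0$ and $y=e^{-\eta N}$. Choose $0<\eta<\gamma/9$ so small that the errors $\nu$ in (4.7) are at most $y^3$. For $z=\theta\pm iy$ with $|\theta|\le r/2$, we then have
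$$\varphi_\theta=az^2\big(1+O(T|z|)\big),\qquad\partial_z\varphi_\theta=2az\big(1+O(T|z|)\big).$$
Choose $r'\le r/2$ with $\log(1/r')=o(N)$, such that $Tr'\to0$ for this particular $T$. For $|\theta|\le r'$, it follows that $|\varphi_\theta|\ge|a|y^2/2$, and
$$\int_{-r'}^{r'}\frac{\partial_z\varphi_\theta}{\varphi_\theta}(\theta\pm iy,0)\,d\theta=\int_{-r'}^{r'}\frac{2\,d\theta}{\theta\pm iy}+o(1).$$

On the rest of $J$, (4.8) gives $|\varphi_\theta(z,0)|\ge1/T$ whenever $|z-\theta|\le y$. There, the values of $\partial_z\varphi_\theta/\varphi_\theta$ at $\theta+iy$ and $\theta-iy$ differ by $O(Ty)=o(1)$. The same is true of $v'(z)R_\theta(z,0)(0,0)$, for every $\theta\in\mathbb T$.

Proposition 4.4 thus applies at both heights. With $F(y)=\int_{\mathbb T}v'(\theta+iy)G(\theta+iy,0)\,d\theta$, it gives
$$F(y)-F(-y)=\int_{-r'}^{r'}\frac{-4iy}{\theta^2+y^2}\,d\theta+o(1)=-4\pi i+o(1),$$
since $y/r'\to0$. By Lemma A.2 and the evenness of $L(0,\cdot)$,
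$$2\,\partial_yL(0,y)=-\operatorname{Im}\big(F(y)-F(-y)\big)=4\pi+o(1).$$
Let $N\to\infty$. The right derivative of a convex function is continuous from the right, so $\kappa(0)=1$. ∎

**Corollary 5.2.** *Statements i) and ii) of the Main Theorem hold.*

*Proof.* By Propositions 3.6 and 5.1, i) holds for almost every $v$, and hence on a dense set.

For rational $E_1$, let $U$ be the set of $v$ for which $E_1\notin\Sigma(v)$, the edge $E_*(v)$ is defined, and $L(E_*(v))>0$. This set is open, and $E_*$ is continuous on it. By Proposition 2.1 a), the subset where $\kappa(E_*(v))\ge2$ is relatively closed in $U$. It has empty interior, so it is nowhere dense. Left endpoints are treated in the same way. Taking the union over $E_1$, we see that i) fails only on a meagre set.

Now suppose that i) holds. The set in ii) is relatively open, by Proposition 2.1 a). Given $E\in\Sigma^+$, take an arbitrarily short interval around $E$ on which $L>0$. By Proposition 2.1 d), it contains a point outside $\Sigma$. It therefore contains an edge, and that edge has acceleration one. ∎

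### 5.2. Asymptotic minimal angle between the invariant curves

From now on $\omega$ is Diophantine, so every large integer is an admissible scale. This forces the bounded solution to decay, and its atom in the spectral measure produces the linear law.

**Proposition 5.3.** *At a rigid edge with positive Lyapunov exponent, the solution (4.1) decays exponentially, and $\alpha(-\varepsilon)=C_1\varepsilon+o(\varepsilon)$ for some $C_1>0$.*

*Proof.* Given $n$ with $|n|$ large, take $N=2|n|$. Every point of $Z_0$ is then at distance at least $|n|$ from $n$. So (4.9) gives $|u(n)|\le Te^{-\gamma|n|}\le e^{-\gamma|n|/2}$.

For $-\varepsilon$ in the gap, $(H_\theta+\varepsilon)^{-1}(n,n)=u_-(n)u_+(n)/W$, where
$$W=u_+(0)u_-(-1)-u_+(-1)u_-(0).$$
Let $\rho_\theta$ be the sum of the spectral measures of $\delta_0$ and $\delta_{-1}$. The cotangent of the angle between the invariant lines at $\theta$ is
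$$\frac{|u_-(0)u_+(0)+u_-(-1)u_+(-1)|}{|W|}=\left|\int\frac{d\rho_\theta(x)}{x+\varepsilon}\right|.$$
The spectrum to the left of the gap contributes $O(1)$. Hence
$$\varepsilon\cot\alpha(-\varepsilon)=\max_\theta f_\varepsilon(\theta)+O(\varepsilon),\qquad f_\varepsilon(\theta)=\int_{[0,\infty)}\frac\varepsilon{x+\varepsilon}\,d\rho_\theta(x).$$
As $\varepsilon\downarrow0$, the maximum decreases. It lies between $\rho_0(\{0\})\ge\|u\|^{-2}$ and $2$, so it has a finite positive limit. We let $C_1$ be the reciprocal of this limit. ∎

### 5.3. Asymptotic behaviour of the Lyapunov exponent

Here we take a scale $N$ comparable to $\log(1/\varepsilon)$, and integrate the reciprocal of the profile. Comparing neighbouring scales shows that the resulting coefficient converges.

**Proposition 5.4.** *At a rigid edge with positive Lyapunov exponent, $L(-\varepsilon)=L(0)+C_2\sqrt\varepsilon+o(\sqrt\varepsilon)$ for some $C_2>0$.*

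*Proof.* Let $y=0$ and $e^{-2\eta N}\le\varepsilon\le e^{-\eta N}$. Fix $0<\eta<\gamma/9$ so small that the errors $\nu$ in (4.5) and (4.7) are at most $\varepsilon^2$.

We first check that the two terms of the profile do not cancel. For large $N$, we have $\operatorname{dist}(-\varepsilon,\Sigma)=\varepsilon$. So (4.5) gives $|\varphi_0(x,\varepsilon)|\ge c\varepsilon$ for real $|x|\le r$. Taking $x^2=|b/a|\varepsilon$ in (4.7), we obtain
$$\left|\frac a{|a|}+\frac b{|b|}\right|\ge\frac1T.$$
In particular, $b/a$ is not a negative number. Projecting onto the bisector of $a$ and $b$ gives
$$|a\theta^2+b\varepsilon|\ge(\theta^2+\varepsilon)/T\qquad\text{for all }\theta\in\mathbb R.\tag{5.1}$$

By (4.7) and (5.1), for $|\theta|\le r$,
$$\varphi_\theta(\theta,\varepsilon)=(a\theta^2+b\varepsilon)\big(1+O(T(|\theta|+\varepsilon))\big).$$
Choose $r'\le r$ with $\log(1/r')=o(N)$, such that $Tr'\to0$ for this $T$. For $|\theta|\le r'$, we then have $|\varphi_\theta|\ge\varepsilon/T$ and
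$$\frac{\partial_\varepsilon\varphi_\theta}{\varphi_\theta}(\theta,\varepsilon)=\frac b{a\theta^2+b\varepsilon}+O\left(T\frac{|\theta|+\varepsilon}{\theta^2+\varepsilon}\right).$$
The error term has integral $O(T)$, since $\log(1/\varepsilon)=O(N)$. By (5.1), extending the integral of the main term to $\mathbb R$ also costs $O(T)$. On the rest of $J$, (4.8) gives $|\varphi_\theta(\theta,\varepsilon)|\ge1/T$.

Proposition 4.4 therefore applies. Together with Lemma A.2, it yields
$$\frac d{d\varepsilon}L(-\varepsilon)=\int_{\mathbb T}G(\theta,\varepsilon)\,d\theta=\frac{A_N}{\sqrt\varepsilon}+O(T),\qquad A_N=\pi\sqrt{b_N/a_N},\tag{5.2}$$
with the principal square root.

The ranges of $\varepsilon$ for $N$ and $N+1$ overlap. Hence $|A_{N+1}-A_N|\le e^{-\eta N/3}$ for large $N$, and $A_N$ converges exponentially fast to a limit $A_\infty$. Since $|A_N|\ge1/T$, this limit is not zero. By (5.2),
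$$\sqrt\varepsilon\,\frac d{d\varepsilon}L(-\varepsilon)\to A_\infty\qquad\text{as }\varepsilon\downarrow0.$$
So $A_\infty$ is real, and it is positive because $\operatorname{Re}A_N\ge0$. Integrating, and using the continuity of $L$, we obtain the claim with $C_2=2A_\infty$. ∎

## Appendix A. Some technical lemmas

**Lemma A.1.** *Fix $D$. Let $I$ be an interval of at most $N$ integers, and let $S\subset I$ be a union of at most $D$ intervals. Given $x\in\mathbb T$, let $n_0\in I$ minimize $|x-n_0\omega|$. Then*
$$\prod_{n\in S}|2\sin\pi(x-n\omega)|\le T,\qquad\prod_{n\in S\setminus\{n_0\}}|2\sin\pi(x-n\omega)|\ge\frac1T.$$

*Proof.* The function $f(x)=\log|2\sin\pi x|$ has mean zero. For $0<s<1/2$, the truncation $f_s=\max\{f,f(s)\}$ is continuous, and $0\le\int f_s\to0$ as $s\to0$. For fixed $s$, unique ergodicity gives
$$\sum_{n\in S}f_s(x-n\omega)=\#S\int f_s+o(N),$$
uniformly in $x$ and $S$. The same holds with $n_0$ removed. Since $f\le f_s$, the upper bound follows.

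For the lower bound, note that $f_s(x)-f(x)\le\log^+(s/|x|)$. By Lemma 3.1, at most $C_0N(2s')^\sigma$ indices $n\in I\setminus\{n_0\}$ satisfy $|x-n\omega|\le s'$. Hence
$$\sum_{n\in I\setminus\{n_0\}}\log^+\frac s{|x-n\omega|}\le\int_0^sC_0N(2s')^\sigma\frac{ds'}{s'}=\frac{C_0(2s)^\sigma}\sigma N.$$
Since $s$ is arbitrarily small, the lower bound follows. ∎

The last lemma is the usual first variation formula for the Lyapunov exponent (compare [Avi15]).

**Lemma A.2.** *Suppose that $H_{\theta+iy}+\varepsilon$ is invertible on $\ell^\infty$ for every $\theta\in\mathbb T$. Then*
$$\partial_yL(-\varepsilon,y)=-\operatorname{Im}\int_{\mathbb T}v'(\theta+iy)G(\theta+iy,\varepsilon)\,d\theta,\qquad\frac{\partial}{\partial\varepsilon}L(-\varepsilon,y)=\operatorname{Re}\int_{\mathbb T}G(\theta+iy,\varepsilon)\,d\theta.$$

*Proof.* By Proposition 2.1 c), the cocycle is uniformly hyperbolic. Let $\Pi$ be the projection onto the unstable line along the stable one.

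Consider a perturbation $A+s\dot A+O(s^2)$, written in a frame adapted to this splitting. Its unstable line is spanned by a vector $(1,O(s))$. The multiplier along that line therefore changes by the factor $1+s\operatorname{tr}(\Pi A^{-1}\dot A)+O(s^2)$, and so
$$\dot L=\operatorname{Re}\int_{\mathbb T}\operatorname{tr}(\Pi A^{-1}\dot A)\,d\theta .$$

A variation $\dot v$ of the potential gives $A^{-1}\dot A=\begin{pmatrix}0&0\\\dot v&0\end{pmatrix}$. The trace is then $\dot v\,\Pi_{12}$, and
$$\Pi_{12}=\frac{u_-(0)u_+(0)}{u_+(0)u_-(-1)-u_+(-1)u_-(0)}=G.$$
Take $\dot v=iv'$ and $\dot v=1$. ∎
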